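\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\Sn}{\mathbb{S}^n}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}

\begin{document}

\title[Linear combinations of area measures]{Uniqueness and non-uniqueness for linear combinations of area measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a linear combination $\sum_k c_kS_k$ of area measures determines all convex bodies up to translation if and only if the sequence $(kc_k)$ is, up to a common sign, non-zero, non-negative and log-concave without internal zeros. In particular, Firey's question on kinematic measures has an affirmative answer for arbitrary convex bodies, while uniqueness for general non-negative coefficients fails in $\bbR^4$ and above, even for smooth, origin-symmetric bodies. We extend the uniqueness to Orlicz type equations. In the isotropic case, we find the sharp lower bound on the growth of the right-hand side under which no evenness assumption is needed.
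\end{abstract}

\maketitle

\section{Introduction}

Let $n\geq2$, let $B$ be the unit ball of $\bbR^{n+1}$, and let $\bar g$, $\bar\nabla$, $\mu$ be the round metric, connection and Lebesgue measure of $\Sn$. For $u\in C^2(\Sn)$ put $\tau[u]=\bar\nabla^2u+u\bar g$ and $Du=\bar\nabla u+ux$, and call $u$ convex if $\tau[u]\geq0$. We study the equation
\begin{equation}\label{main eq}
\sum_{k=1}^n\alpha_k\sigma_k(\tau[u])=\psi(u,|Du|)f,
\end{equation}
where $\sigma_k$ is the $k$th elementary symmetric function of the eigenvalues. If $u$ is the support function $h_K$ of a convex body $K$, the left-hand side is the density of
\[
S_c(K,\cdot):=\sum_{k=1}^nc_kS_k(K,\cdot),\qquad c_k=\binom nk\alpha_k,
\]
where $S_k(K,\cdot)$ is the $k$th area measure. The measure $S_c(K,\cdot)$ is defined for every convex body, and the question whether it determines $K$ up to translation goes back to Firey \cite{Fir74,Fir75} and Schneider \cite{Sch76}; see \cite[p.~454]{Sch14}.

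When exactly one $c_k$ is non-zero, the answer is the Aleksandrov--Fenchel--Jessen theorem. Schneider \cite{Sch76} proved uniqueness for $n=2$ and non-negative coefficients. Ivaki \cite[Thm.~1.1]{Iva23} treated the even isotropic case in all dimensions: if $\alpha_k\geq0$, at least two $\alpha_k$ are positive, $\ell$ is the least index with $\alpha_\ell>0$, $f\equiv1$, and
\begin{equation}\label{Ivaki cond}
s\,\partial_1\psi(s,t)>-\ell\,\psi(s,t),\qquad \partial_2\psi\geq0,
\end{equation}
then positive, even, convex solutions of \eqref{main eq} are constant. Recently, Cabezas-Moreno \cite{Cab26} proved uniqueness for $S_c$ among bodies of class $C^2_+$ when $(c_k)$ is non-negative and log-concave without internal zeros. This answers Firey's question in that class.

Our first result solves the uniqueness problem for all coefficients and all convex bodies. We call $c\in\bbR^n$ \emph{admissible} if the numbers $\beta_k:=kc_k$ are non-negative, the set $\{k:\beta_k>0\}$ is a non-empty interval of integers $\{\ell,\dots,m\}$, and
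\[
\beta_k^2\geq\beta_{k-1}\beta_{k+1},\qquad 2\leq k\leq n-1.
\]

\begin{thm}\label{classification}
For $c\in\bbR^n\setminus\{0\}$ the following are equivalent.
\begin{enumerate}
\item[(a)] Any two convex bodies $K,L\subset\bbR^{n+1}$ with $S_c(K,\cdot)=S_c(L,\cdot)$ are translates of each other.
\item[(b)] Either $c$ or $-c$ is admissible.
\end{enumerate}
If all $c_k\geq0$ and $c$ is not admissible, then there are distinct smooth, strictly convex, origin-symmetric bodies $K,L$ with $S_c(K,\cdot)=S_c(L,\cdot)$.
\end{thm}

Log-concavity of $(kc_k)$ is strictly weaker than log-concavity of $(c_k)$, so the uniqueness statement goes beyond \cite{Cab26} also for smooth bodies. For example, when $n=3$ and $c_k\geq0$, uniqueness holds precisely when $4c_2^2\geq3c_1c_3$, whereas \cite{Cab26} requires $c_2^2\geq c_1c_3$. The function $\sigma_1+\sigma_3$ of the principal radii does not determine a smooth, strictly convex body up to translation for any $n\geq3$.

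Up to normalization, Firey's kinematic measure of $K$ with respect to a fixed convex body $L$ is
\[
\kappa_L(K,\cdot)=\sum_{k=0}^n\binom nkW_{k+1}(L)S_k(K,\cdot),
\]
where $W_j$ denotes the $j$th quermassintegral. The term $k=0$ does not depend on $K$. For the others, $\beta_k=n\binom{n-1}{k-1}W_{k+1}(L)$ is a product of positive log-concave sequences, by the Aleksandrov--Fenchel inequality. Hence Firey's question has a positive answer with no regularity assumption.

\begin{cor}
Let $K_1,K_2,L$ be convex bodies. If $\kappa_L(K_1,\cdot)=\kappa_L(K_2,\cdot)$, then $K_2$ is a translate of $K_1$.
\end{cor}

We derive the uniqueness part of Theorem \ref{classification} from a result on \eqref{main eq} with non-homogeneous right-hand side and arbitrary measure data.

\begin{thm}\label{Orlicz}
Let $c$ be admissible with $\ell<m$, and let $\psi:(0,\infty)\to(0,\infty)$ be a $C^1$ function with
\begin{equation}\label{psi cond}
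0\leq s\psi'(s)\leq\ell\,\psi(s),\qquad s>0.
\end{equation}
If the convex bodies $K,L$ contain the origin in their interiors and
\[
\frac{dS_c(K,\cdot)}{\psi(h_K)}=\frac{dS_c(L,\cdot)}{\psi(h_L)},
\]
then $L$ is a translate of $K$. If $\psi$ is strictly increasing, then $K=L$.
\end{thm}

This includes the $L_p$ problem $\psi(s)=s^{p-1}$ for $1\leq p\leq\ell+1$. Neither constant in \eqref{psi cond} can be improved; see the remark at the end of the paper. For results on a single area measure, see \cite{Lut93} and \cite[Thm.~1.1]{LW23}.

Finally, we return to the isotropic equation with arbitrary non-negative coefficients. We determine which lower bounds in \eqref{Ivaki cond} allow the evenness assumption to be dropped.

\begin{thm}\label{isotropic}
Let $\alpha_k\geq0$, not all zero, and let $f\equiv1$.
\begin{enumerate}
\item[(i)] Suppose $\psi:(0,\infty)^2\to(0,\infty)$ is $C^1$, with $\partial_1\psi\geq0$ and $\partial_2\psi\geq0$. Then every positive, convex $C^2$ solution of \eqref{main eq} is the support function of a ball. If $\partial_1\psi+\partial_2\psi>0$, the ball is centred at the origin.
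\item[(ii)] For every $\delta>0$ there is a smooth $\psi=\psi(s)>0$ with $|s\psi'(s)|\leq\delta\psi(s)$ such that \eqref{main eq} has a smooth solution $u>0$ with $\tau[u]>0$ which is not the support function of a ball.
\end{enumerate}
\end{thm}

Part (i) extends \cite[Thm.~1.2]{Iva23} and the corresponding result of Li and Wan \cite{LW23} from a single $\sigma_k$ to sums. It is proved by Aleksandrov reflection, applied to the support function as in \cite{CG96}. It does not cover the part of \eqref{Ivaki cond} where $\partial_1\psi<0$; by (ii), some additional assumption is needed there. Non-spherical solutions for the Gauss curvature appear in \cite{Sar22}.

\begin{remark}
The proof in \cite{Cab26} applies the generalized Aleksandrov--Fenchel inequality of Ross, S\"u\ss{} and Wannerer \cite[Thm.~8.8]{RSW25} to a secant of the map $K\mapsto S_c(K,\cdot)$. The relevant polynomial is dually Lorentzian only if $(c_k)$ is log-concave, and the equality cases in \cite{RSW25} require $C^2_+$ bodies. We work with the derivative of this map, along a suitably chosen curve from $K$ to $L$. The inequality we need is Lemma \ref{Hodge}. Without its remainder term it is a special case of \cite[Thm.~8.8]{RSW25}; compare \cite[Sec.~5]{Cab26}. The remainder term is what makes regularity unnecessary.
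\end{remark}

\section{Background}

A convex body is a compact convex set with interior points. It is called smooth and strictly convex if its support function $h$ is $C^\infty$ and $\tau[h]>0$. We refer to \cite{Sch14} for the facts below.

The mixed volume $V$ of $n+1$ non-empty compact convex sets is continuous and translation invariant. It is positive exactly when the sets contain segments with linearly independent directions. We identify sets with their support functions, so that $B$ is the constant $1$, and extend $V$ multilinearly to the space $\cD$ of differences of support functions. Writing $M[k]$ for $k$ copies of $M$, we have
\[
V(f,M[k],B[n-k])=\frac1{n+1}\int f\,dS_k(M,\cdot),\qquad f\in\cD.
\]
The measure $S_k(M,\cdot)$ is translation invariant and homogeneous of degree $k$ in $M$, and its centroid is the origin. Moreover, $S_0=\mu$ and
\begin{equation}\label{Steiner}
S_k(M+rB,\cdot)=\sum_{j=0}^k\binom kjr^{k-j}S_j(M,\cdot).
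\end{equation}

For $1\leq k\leq n$ and $f,g\in\cD$, set
\begin{align*}
V_k^M(f,g)&=V(f,g,M[k-1],B[n-k]),\\
Q_M(f,g)&=\sum_{k=1}^n\beta_kV_k^M(f,g).
\end{align*}
If $M$ is a convex body, we also set
\[
\Theta_k^M(f,g)=\frac{V_k^M(f,h_M)V_k^M(g,h_M)}{V_k^M(h_M,h_M)}-V_k^M(f,g).
\]
Note that $\Theta_k^M(h_M,\cdot)=0$ and $\Theta_k^{rM}=r^{k-1}\Theta_k^M$. The Aleksandrov--Fenchel inequality \cite[Thm.~7.3.1]{Sch14} gives
\begin{equation}\label{AF}
\Theta_k^M(f,f)\geq0,\qquad f\in\cD.
\end{equation}
Indeed, by approximation we may take $f$ smooth and $M$ smooth and strictly convex. Then $f+ah_M$ is a support function for large $a$.

Let $K,L$ be convex bodies, $1\leq k\leq n$, and $W(M)=V(M[k+1],B[n-k])$. We use three further classical results \cite[Secs.~7.4, 7.6, 8.1]{Sch14}.
\begin{enumerate}
\item[(A)] $V(L,K[k],B[n-k])^{k+1}\geq W(K)^kW(L)$.
\item[(B)] If $t\mapsto W((1-t)K+tL)^{1/(k+1)}$ is affine on $[0,1]$, then $K$ and $L$ are homothetic.
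\item[(C)] If $S_k(K,\cdot)=S_k(L,\cdot)$, then $K$ and $L$ are translates.
\end{enumerate}

Suppose $\alpha_k\geq0$, with $\ell$ the least index for which $\alpha_\ell>0$. Write $F=\sum_k\alpha_k\sigma_k$ and $F^{ij}=\partial F/\partial\tau_{ij}$. For $\tau\geq0$, we have $F(\tau)>0$ if and only if $\tau$ has rank at least $\ell$, and in that case $F^{ij}(\tau)$ is positive definite. For smooth $u$, the tensor $F^{ij}(\tau[u])$ is divergence free.

\section{Uniqueness}

We begin with a discrete analogue of the Brascamp--Lieb variance inequality \cite{BL76}, proved by the usual duality argument.

\begin{lemma}\label{discrete}
Let $\pi_\ell,\dots,\pi_m>0$ and $\pi_{\ell-1}=0$, and suppose that
\[
\delta_k:=1-\frac{\pi_k\pi_{k-2}}{\pi_{k-1}^2}\geq0,\qquad \ell<k\leq m.
\]
Let $\rho_k\in\bbR$ and $d_k\geq0$ satisfy $\sum_{k=\ell}^m\pi_k\rho_k=0$ and $\pi_k(\rho_k-\rho_{k-1})^2\leq\delta_kd_k$ for $\ell<k\leq m$. Then
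\[
\sum_{k=\ell}^m\pi_k\rho_k^2\leq\sum_{k=\ell+1}^md_k.
\]
\end{lemma}

\begin{proof}
Let $A$ be the left-hand side and $G_k=\sum_{j=k}^m\pi_j\rho_j$. Then $G_\ell=G_{m+1}=0$ and $\pi_k\rho_k=G_k-G_{k+1}$. We have $\pi_\ell\rho_\ell^2=G_{\ell+1}^2/\pi_\ell$, and for $\ell<k\leq m$,
\begin{align*}
\pi_k\rho_k^2={}&\Big(\frac1{\pi_k}-\frac1{\pi_{k-1}}\Big)G_k^2+\Big(\frac1{\pi_k}-\frac{\pi_{k-1}}{\pi_k^2}\Big)G_{k+1}^2\\
&+\pi_{k-1}\Big(\frac{G_k}{\pi_{k-1}}-\frac{G_{k+1}}{\pi_k}\Big)^2.
\end{align*}
Dropping the last square and summing gives $A\geq\sum_{k>\ell}\delta_kG_k^2/\pi_k$. Summation by parts and the Cauchy--Schwarz inequality now yield
\[
A=\sum_{k>\ell}G_k(\rho_k-\rho_{k-1})\leq\sum_{k>\ell}|G_k|\sqrt{\frac{\delta_kd_k}{\pi_k}}\leq A^{1/2}\Big(\sum_{k>\ell}d_k\Big)^{1/2}.\qedhere
\]
\end{proof}

\begin{lemma}\label{Hodge}
Let $c$ be admissible and let $M$ be a convex body. If $f\in\cD$ and $Q_M(f,h_M)=0$, then
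\[
Q_M(f,f)+\beta_\ell\,\Theta_\ell^M(f,f)\leq0.
\]
\end{lemma}

\begin{proof}
We omit the superscript $M$. Put
\[
w_k=V(M[k+1],B[n-k])>0,\qquad \rho_k=\frac{V(f,M[k],B[n-k])}{w_k},
\]
for $-1\leq k\leq n$ and $0\leq k\leq n$, respectively. For $1\leq k\leq n$, the definitions give $V_k(f,f)=w_k\rho_k^2-\Theta_k(f,f)$ and
\[
\Theta_k(f,1)=w_{k-1}(\rho_k-\rho_{k-1}),\qquad \Theta_k(1,1)=\frac{w_{k-1}^2}{w_k}-w_{k-2}.
\]
By \eqref{AF}, we have $\Theta_k(1,1)\geq0$ and $\Theta_k(f,1)^2\leq\Theta_k(1,1)\Theta_k(f,f)$. That is,
\begin{equation}\label{CS}
w_k(\rho_k-\rho_{k-1})^2\leq\Big(1-\frac{w_kw_{k-2}}{w_{k-1}^2}\Big)\Theta_k(f,f),
\end{equation}
and the bracket is non-negative.

Let $\pi_k=\beta_kw_k$ for $\ell\leq k\leq m$, and $\pi_{\ell-1}=0$. Since $c$ is admissible,
\[
\delta_k\geq1-\frac{w_kw_{k-2}}{w_{k-1}^2}\geq0,\qquad \ell<k\leq m.
\]
Also $\sum_k\pi_k\rho_k=Q_M(f,h_M)=0$. By \eqref{CS}, Lemma \ref{discrete} applies with $d_k=\beta_k\Theta_k(f,f)$. Therefore
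\[
Q_M(f,f)=\sum_{k=\ell}^m\pi_k\rho_k^2-\sum_{k=\ell}^m\beta_k\Theta_k(f,f)\leq-\beta_\ell\Theta_\ell(f,f).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{Orlicz}]
Let $\nu$ be the finite measure with
\[
dS_c(K,\cdot)=(n+1)\psi(h_K)\,d\nu,\qquad dS_c(L,\cdot)=(n+1)\psi(h_L)\,d\nu.
\]
For a convex body $M$ with the origin in its interior, and $g,\tilde g\in\cD$, define
\begin{align*}
E_M(g)&=\sum_kc_kV(g,M[k],B[n-k])-\int g\,\psi(h_M)\,d\nu,\\
H_M(g,\tilde g)&=Q_M(g,\tilde g)-\int g\tilde g\,\psi'(h_M)\,d\nu.
\end{align*}
Then $E_K=E_L=0$. If $M$ varies among positive combinations of $K$ and $L$, and its support function has velocity $v$, then $E_M(g)$ has derivative $H_M(g,v)$. For $t\in[0,1]$, put
\[
N_t=(1-t)K+tL,\qquad h_t=h_{N_t},\qquad f=h_L-h_K.
\]
Let $W(M)=V(M[\ell+1],B[n-\ell])$.

\emph{Step 1: a curve from $K$ to $L$.} We rescale $N_t$ so that it satisfies the equation tested against its own support function, as in the Nehari manifold method. For $r>0$ let
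\begin{align*}
R(t,r)&=r^{-\ell}E_{rN_t}(h_t)\\
&=\sum_{k=\ell}^mc_kr^{k-\ell}V(N_t[k+1],B[n-k])-\int h_t\,\frac{\psi(rh_t)}{r^\ell}\,d\nu.
\end{align*}
By \eqref{psi cond}, $\psi(s)/s^\ell$ is non-increasing. Since $m>\ell$, it follows that $\partial_rR>0$ and that $R\to\infty$ as $r\to\infty$. If $r$ is so small that $rh_t\leq h_K$, then
\[
\int h_t\,\frac{\psi(rh_t)}{r^\ell}\,d\nu\geq\frac1{n+1}\int\frac{h_t^{\ell+1}}{h_K^\ell}\,dS_c(K,\cdot).
\]
H\"older's inequality and (A) give
\[
\frac1{n+1}\int\frac{h_t^{\ell+1}}{h_K^\ell}\,dS_\ell(K,\cdot)\geq\frac{V(N_t,K[\ell],B[n-\ell])^{\ell+1}}{W(K)^\ell}\geq W(N_t).
\]
Consequently
\[
\limsup_{r\to0}R(t,r)\leq-\frac{c_m}{n+1}\int\frac{h_t^{\ell+1}}{h_K^\ell}\,dS_m(K,\cdot)<0.
\]
Thus $R(t,\cdot)$ has a unique zero $r(t)$. By the implicit function theorem $r\in C^1[0,1]$, and $r(0)=r(1)=1$. With $M_t=r(t)N_t$, we have
\begin{equation}\label{constraint}
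E_{M_t}(h_t)=0,\qquad q(t):=H_{M_t}(h_t,h_t)=r^\ell\,\partial_rR(t,r(t))>0.
\end{equation}

\emph{Step 2: a Riccati inequality.} Write $H=H_{M_t}$ and $\Theta=\Theta_\ell^{M_t}$. The support function of $M_t$ has velocity $v=r'h_t+rf$. Let $y(t)=E_{M_t}(f)$, so that $y(0)=y(1)=0$ and $y'=H(f,v)$. Differentiating the first identity in \eqref{constraint} gives $H(h_t,v)=-y$. Hence
\begin{equation}\label{Hvv}
H(v,v)=-r'y+ry'=r^2(y/r)'.
\end{equation}

Consider the form $\tilde H=H+\beta_\ell\Theta$. By Lemma \ref{Hodge} and $\psi'\geq0$, it is negative semi-definite on a hyperplane of $\cD$. It is therefore not positive definite on any two-dimensional subspace. Since $\Theta(h_t,\cdot)=0$, we have $\tilde H(h_t,h_t)=q>0$, and the function $g=v+(y/q)h_t$ satisfies $\tilde H(g,h_t)=0$. It follows that
\[
0\geq\tilde H(g,g)=H(v,v)+\beta_\ell r^2\Theta(f,f)-\frac{y^2}q.
\]
By \eqref{Hvv}, the function $z=y/r$ satisfies
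\[
z'\leq\frac{z^2}q-\beta_\ell\,\Theta_\ell^{M_t}(f,f),\qquad z(0)=z(1)=0.
\]
Let $a(t)=\exp(-\int_0^tz/q)$. Then $(az)'\leq-\beta_\ell a\,\Theta_\ell^{M_t}(f,f)$. Integrating over $[0,1]$ and using \eqref{AF}, we conclude that the continuous function $t\mapsto\Theta_\ell^{M_t}(f,f)$ vanishes identically.

\emph{Step 3: conclusion.} By homogeneity $\Theta_\ell^{N_t}(f,f)=0$, so
\[
\frac{d^2}{dt^2}W(N_t)^{\frac1{\ell+1}}=-\ell\,W(N_t)^{-\frac\ell{\ell+1}}\,\Theta_\ell^{N_t}(f,f)=0.
\]
By (B), $L=\lambda K+b$ with $\lambda>0$ and $b\in\bbR^{n+1}$. Interchanging $K$ and $L$ if necessary, we may assume $\lambda\geq1$. On $\omega=\{x\in\Sn:\langle b,x\rangle\leq0\}$, condition \eqref{psi cond} gives $\psi(h_L)\leq\psi(\lambda h_K)\leq\lambda^\ell\psi(h_K)$. Thus
\[
\sum_{k=\ell}^mc_k\lambda^kS_k(K,\omega)=S_c(L,\omega)\leq\lambda^\ell\sum_{k=\ell}^mc_kS_k(K,\omega).
\]
The measure $S_m(K,\cdot)$ is non-zero and has its centroid at the origin, so $S_m(K,\omega)>0$. As $m>\ell$, this forces $\lambda=1$.

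Now $S_c(K,\cdot)=S_c(L,\cdot)$, so $\psi(h_K)=\psi(h_L)$ holds $\nu$-almost everywhere. If $\psi$ is strictly increasing, then $\langle b,x\rangle=0$ almost everywhere with respect to $S_m(K,\cdot)$. This means $V([-b,b],K[m],B[n-m])=0$, whence $b=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{classification}, (b)$\Rightarrow$(a)]
We may assume that $c$ is admissible. If $\ell=m$, use (C). If $\ell<m$, translate each body so that it contains the origin in its interior, and apply Theorem \ref{Orlicz} with $\psi\equiv1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{isotropic} (i)]
Fix $e\in\Sn$ and write $x_e=\langle x,e\rangle$, $x^*=x-2x_ee$ and $\Omega=\{x\in\Sn:x_e>0\}$. The function $u^*(x)=u(x^*)$ is also a convex solution. Both $\tau[u]$ and $\tau[u^*]$ have rank at least $\ell$, and so do their convex combinations. Subtracting the two equations, we find that $w=u-u^*$ solves $\cL w=0$, where
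\[
\cL z=a^{ij}\tau[z]_{ij}-b_1z-b_2\langle Du+Du^*,Dz\rangle.
\]
Here the coefficients are continuous, $a^{ij}$ is positive definite, and $b_1,b_2\geq0$. The one-homogeneous extension of $u$ is convex and has gradient $Du$. Hence, on $\Omega$,
\[
\langle Du+Du^*,e\rangle(x)=\frac{\langle Du(x)-Du(x^*),x-x^*\rangle}{2x_e}\geq0.
\]
Since $\tau[x_e]=0$ and $Dx_e=e$, we obtain $\cL x_e\leq0$ on $\Omega$.

Suppose $w>0$ somewhere in $\Omega$. As $w=0$ on $\partial\Omega$, the number $\varepsilon=\sup_\Omega w/x_e$ is finite and positive. The function $z=w-\varepsilon x_e$ satisfies $z\leq0$ and $\cL z\geq0$ in $\Omega$, and vanishes on $\partial\Omega$. Because $z\leq0$, the strong maximum principle and Hopf's lemma apply whatever the sign of the zeroth order coefficient. They show that either $z\equiv0$ or $z\leq-\eta x_e$ on $\Omega$ for some $\eta>0$. The second alternative contradicts the definition of $\varepsilon$. So $w=\varepsilon x_e$ on $\Omega$, and by reflection on all of $\Sn$. If $w<0$ somewhere in $\Omega$, we argue with $-w$. In every case $w$ is linear.

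Choose $b$ so that $\tilde u=u-\langle b,\cdot\rangle$ is $L^2$-orthogonal to the linear functions. Then $\tilde u-\tilde u^*$ is both linear and orthogonal to the linear functions, so it vanishes. Since $e$ was arbitrary, $\tilde u$ is a constant $r$, and $r>|b|$. If $b\neq0$, the equation at $\pm b/|b|$ gives
\[
\psi(r+|b|,r+|b|)=\psi(r-|b|,r-|b|),
\]
which is impossible when $\partial_1\psi+\partial_2\psi>0$.
\end{proof}

\section{Non-uniqueness}

For $2\leq k\leq n-1$, we write $x=(x',x'')\in\bbR^k\times\bbR^{n+1-k}$ and $G=O(k)\times O(n+1-k)$. All $G$-invariant functions are even.

\begin{lemma}\label{two directions}
Suppose $c\neq0$ has non-negative entries and is not admissible. Then for some $2\leq k\leq n-1$ there is a $G$-invariant ellipsoid $M$ such that $h_M$ and $1$ span a two-dimensional space on which $Q_M$ is positive definite.
\end{lemma}

\begin{proof}
There is $2\leq k\leq n-1$ for which one of the following holds:
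\begin{enumerate}
\item $\beta_k^2<\beta_{k-1}\beta_{k+1}$;
\item $\beta_k=0<\beta_{k+1}$, and $\beta_i>0$ for some $i<k$.
\end{enumerate}
Let $C$ be the unit ball of $\bbR^k\times\{0\}$ and $v_j=V(C[j],B[n+1-j])$. Then $v_j>0$ for $j\leq k$, and $v_j=0$ for $j>k$. For $t>0$,
\begin{gather*}
Q_{tC}(1,1)=\sum_{j\leq k+1}\beta_jv_{j-1}t^{j-1},\qquad Q_{tC}(h_C,1)=\sum_{j\leq k}\beta_jv_jt^{j-1},\\
Q_{tC}(h_C,h_C)=\sum_{j\leq k-1}\beta_jv_{j+1}t^{j-1}.
\end{gather*}
In case (1), the determinant of this Gram matrix is
\[
(\beta_{k-1}\beta_{k+1}-\beta_k^2)\,v_k^2\,t^{2k-2}+O(t^{2k-3}),\qquad t\to\infty.
\]
In case (2), take the largest such $i$. The product of the diagonal entries is at least $\beta_i\beta_{k+1}v_{i+1}v_kt^{k+i-1}$, while the square of the off-diagonal entry is $O(t^{2i-2})$. In both cases the matrix is positive definite for large $t$. Fix such a $t$. By continuity of mixed volumes, we may take $h_M=t(|x'|^2+\eta^2|x''|^2)^{1/2}$ with $\eta>0$ small.
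\end{proof}

We now pass from the linearized equation to the equation itself by bifurcation from a simple eigenvalue, in the spirit of \cite{CR71}. No transversality condition is needed.

\begin{lemma}\label{bifurcation}
Suppose $c\neq0$ has non-negative entries and is not admissible. Then there are distinct smooth, strictly convex, origin-symmetric bodies $K,L$ with $S_c(K,\cdot)=S_c(L,\cdot)$.
\end{lemma}

\begin{proof}
Let $k$ and $M$ be as in Lemma \ref{two directions}. For $s\in[0,1]$ put $M_s=(1-s)B+sM$ and $u_s=h_{M_s}$. Let $\cF(u)=F(\tau[u])$, where $\alpha_j=c_j/\binom nj$. The linearization of $\cF$ at $u_s$ is
\[
\cL_sv=F^{ij}(\tau[u_s])\,\tau[v]_{ij}.
\]
It is elliptic, commutes with $G$, and satisfies
\[
\int\tilde v\,\cL_sv\,d\mu=(n+1)Q_{M_s}(\tilde v,v).
\]
In particular it is self-adjoint. Let $\lambda_1(s)\geq\lambda_2(s)\geq\cdots$ be its eigenvalues on $G$-invariant functions.

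These eigenvalues are simple. Indeed, invariant functions depend only on $\theta=\arcsin|x''|$. If $\phi,\chi$ are invariant eigenfunctions with the same eigenvalue, then the vector field $F^{ij}(\phi\bar\nabla_j\chi-\chi\bar\nabla_j\phi)$ is divergence free. Integrating its divergence over $\{\theta<\theta_0\}$ shows that $\phi\chi'-\chi\phi'$ vanishes at every $\theta_0\in(0,\pi/2)$. On this interval $\phi$ and $\chi$ solve the same regular second order linear ODE, so they are proportional.

Fix $\gamma\in(0,1)$, and let $X$ and $Y$ be the spaces of $G$-invariant functions in $C^{2,\gamma}(\Sn)$ and $C^{\gamma}(\Sn)$, respectively. By simplicity, $\lambda_2(s)$ is continuous and has an eigenfunction $\phi_s\in X$ of unit $L^2$-norm depending continuously on $s$. The operator $\cL_0$ is a positive multiple of $\bar\Delta+n$, which has one positive eigenvalue and no kernel on even functions. Together with Lemma \ref{two directions} and the min-max principle, this gives
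\begin{equation}\label{signs}
\lambda_2(0)<0<\lambda_2(1).
\end{equation}

Define $T:\bbR^2\times X\times\bbR\to Y\times\bbR$ by
\[
T(s,\varepsilon,w,\lambda)=\Big(\frac{\cF(u_s+\varepsilon w)-\cF(u_s)}\varepsilon-\lambda w,\ \int w^2\,d\mu-1\Big).
\]
Since $\cF$ is a polynomial map, so is $T$, and at $\varepsilon=0$ its first component is $\cL_sw-\lambda w$. For $s\in[0,1]$, the map $T$ vanishes at $(s,0,\phi_s,\lambda_2(s))$. Its derivative there with respect to $(w,\lambda)$ is
\[
(\dot w,\dot\lambda)\mapsto\Big((\cL_s-\lambda_2(s))\dot w-\dot\lambda\phi_s,\ 2\int\phi_s\dot w\,d\mu\Big).
\]
This is an isomorphism $X\times\bbR\to Y\times\bbR$, by Schauder theory, the Fredholm alternative and simplicity. By the implicit function theorem and compactness of $[0,1]$, there are $\varepsilon_0>0$ and a continuous solution $(w,\lambda)(s,\varepsilon)$ of $T=0$ on $[0,1]\times[0,\varepsilon_0]$ which equals $(\phi_s,\lambda_2(s))$ at $\varepsilon=0$.

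Fix $\varepsilon>0$ so small that $\tau[u_s+\varepsilon w(s,\varepsilon)]>0$ for all $s$ and, by \eqref{signs}, $\lambda(0,\varepsilon)<0<\lambda(1,\varepsilon)$. Then $\lambda(s,\varepsilon)=0$ for some $s$. For this $s$ and $w=w(s,\varepsilon)$,
\[
\cF(u_s+\varepsilon w)=\cF(u_s),\qquad w\neq0.
\]
By elliptic regularity, $u_s+\varepsilon w$ is smooth. Take $K=M_s$, and let $L$ be the body with support function $u_s+\varepsilon w$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{classification}, (a)$\Rightarrow$(b)]
Suppose neither $c$ nor $-c$ is admissible. Changing the sign, we may assume that $P(t)=\sum_kc_kt^k$ has degree $m$ and $c_m>0$. Distinct origin-symmetric bodies are never translates. So if all $c_k\geq0$, Lemma \ref{bifurcation} shows that (a) fails, and it also proves the last assertion of the theorem.

Suppose some $c_k<0$. Let $r$ be the largest real zero of the product $P'P''\cdots P^{(m-1)}$. It exists and is positive, because $P^{(k)}(0)<0$ and $P^{(k)}$ has a positive leading coefficient. Put $\tilde c_j=P^{(j)}(r)/j!$ for $1\leq j\leq n$. Then all $\tilde c_j\geq0$, $\tilde c_m>0$, and $\tilde c_j=0$ for some $j<m$. By \eqref{Steiner},
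\[
S_c(N+rB,\cdot)=S_{\tilde c}(N,\cdot)+P(r)\mu
\]
for every non-empty compact convex set $N$.

If $\tilde c_1=0$, let $N$ be a segment. Then $S_j(N,\cdot)=0$ for $j\geq2$, and hence $S_c(N+rB,\cdot)=S_c(rB,\cdot)$. If $\tilde c_1>0$, then $\tilde c$ has an internal zero. Lemma \ref{bifurcation} gives bodies $K,L$ for $\tilde c$, and $S_c(K+rB,\cdot)=S_c(L+rB,\cdot)$. In both cases (a) fails.
\end{proof}

\begin{proof}[Proof of Theorem \ref{isotropic} (ii)]
Let $u=g_\varepsilon(x_1)$, where $g_\varepsilon(t)=2+t+\varepsilon t^2$ and $\varepsilon>0$ is small. Then $u>0$, and $u$ is not the support function of a ball. The eigenvalues of $\tau[u]$ are $2+\varepsilon(2-3x_1^2)$ and, $n-1$ times, $2-\varepsilon x_1^2$. Thus $\tau[u]>0$ and $F(\tau[u])=P_\varepsilon(x_1)$, where $P_\varepsilon(t)$ is a polynomial in $(\varepsilon,t)$ and $P_0$ is a positive constant.

On $[-1,1]$ we have $g_\varepsilon'\geq1/2$. Hence $F(\tau[u])=\psi(u)$ with $\psi=P_\varepsilon\circ g_\varepsilon^{-1}$, and $s\psi'/\psi=O(\varepsilon)$ on the range of $u$. For small $\varepsilon$, extend $s\psi'/\psi$ to a smooth function on $(0,\infty)$ bounded by $\delta$ in absolute value. Integration gives the required extension of $\psi$.
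\end{proof}

\begin{remark}
The two constants in \eqref{psi cond} are optimal for every admissible $c$ with $\ell<m$. The solution $u$ just constructed and the function $g_\varepsilon(x_2)$ solve the same equation, and their bodies are not translates. So the lower bound $0$ cannot be replaced by $-\delta\psi$ for any $\delta>0$. If $\psi(s)=s^q$ with $\ell<q<m$, then $r^{-q}\sum_kc_kr^k$ tends to infinity both as $r\to0$ and as $r\to\infty$. Two origin-centred balls of different radii then satisfy the hypothesis on the measures in Theorem \ref{Orlicz}, so $\ell$ cannot be increased.
\end{remark}

\end{document}
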